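\documentclass[11pt]{report}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\define}[1]{\textbf{#1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1.}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\title{Open Circuits and Transformerless Synthesis of Linear Size}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study `open' circuits of resistors, inductors and capacitors, which are glued along terminals and `black-boxed' by minimizing dissipation over their internal nodes. We first give conditions under which a passive response can be built without transformers, provided that its terminals have some spare capacitance or inductance. We then show how to cut a circuit into a chain of open pieces, one for each range of frequencies, without changing its black box.

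It follows that every positive-real rational function of degree $n\geq1$ is exactly the impedance of a circuit with $O(n)$ resistors, inductors and capacitors and no transformers. This order of growth is optimal. The classical construction of Bott and Duffin, and its later refinements, use exponentially many elements.
\end{abstract}

\tableofcontents

\chapter{Introduction}

An open system can be studied through the relation it imposes at its boundary. Baez and Fong showed that this `black-boxing' respects the gluing of electrical circuits \cite{BaezFong}. Pollard's thesis does the same for Markov processes and reaction networks, and treats detailed balanced processes by rescaling each state until the process becomes a circuit \cite{Pollard}. In both settings an open piece may be replaced by any other with the same black box. We apply this principle to the inverse problem of finding a small circuit with a given black box. A similar rescaling appears in the proof of Lemma \ref{lem:groups}.

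A real rational function $Z(s)$ is \define{positive-real} if it is analytic with non-negative real part for $\re s>0$. Brune showed that these are the impedances of passive circuits when transformers are allowed \cite{Brune}. Bott and Duffin proved in 1949 that resistors, inductors and capacitors suffice \cite{BottDuffin}. Each round of their procedure replaces a function of degree $n$ by two of degree at most $n-2$, so the number of elements grows like $2^{n/2}$. Reza, Pantell, and Fialkow and Gerst saved one element per round \cite{FialkowGerst,Pantell,Reza}. Miyata's method of splitting the real part is more economical, but does not apply to every function \cite{Miyata}.

How many elements are really needed has remained open. Kalman drew renewed attention to minimal synthesis \cite{Kalman}, and the invention of the inerter made it a question in mechanics too \cite{Smith}. In degree two, Hughes and Smith proved that the classical circuits can be optimal among series-parallel circuits \cite{HughesSmith}, and Hughes did so among all circuits \cite{Hughes}. Hughes also notes that the general procedures have not been improved since the 1950s. To our knowledge the best published bound for all functions of degree $n$ is exponential. We prove in Theorem \ref{thm:main} that the true order of growth is linear.

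The difficulty is that many resistors may be needed, at wildly different impedance levels, while none of them may carry current at a frequency where $\re Z$ vanishes. Our resistors share one lossless structure which enforces all these conditions at once.

Here is the plan. In Chapter \ref{ch:open} we set up open circuits and write a passive response in terms of one resistor and a family of lossless `modes'. In Chapter \ref{ch:charge} we remove the transformers from several kinds of response, at the cost of extra capacitors or inductors at the terminals. In Chapter \ref{ch:cut} we share out the modes among groups, and replace the one resistor by a chain of pieces whose levels can be chosen separately. In Chapter \ref{ch:linear} we glue these pieces together.

\chapter{Open circuits}\label{ch:open}

The material in this chapter is essentially classical. For the Foster and Cauer expansions see \cite{Guillemin}. The doubling trick below is the lattice of circuit theory, known in linear algebra as Gremban's reduction \cite{Gremban}. Limits of circuits are also used by Hughes \cite{HughesBicubic}. The expansion into modes is a form of Darlington's synthesis \cite{Darlington}.

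We write $A\lesssim B$ for $A\le CB$, and $A\asymp B$ if also $B\lesssim A$. No constant ever depends on $n$ or on the function being realized. We use $t=\log\omega$ alongside the frequency $\omega>0$, and measure all distances in $t$.

\section{Principle of minimum dissipation}

A \define{circuit} is a finite graph whose edges, or \define{elements}, have admittances $cs^j$ with $c>0$ and $j\in\{-1,0,1\}$. For real $s>0$, its \define{dissipation} is the sum over elements of $cs^j(y-y')^2$, where $y,y'$ are the potentials at the ends. Its \define{black box} is the minimum of the dissipation with the terminal potentials held fixed. With two terminals this is $Y(s)(y-y')^2$, where $Y=1/Z$ is the admittance. Gluing adds dissipations, and minima can be taken in stages. Hence black boxes compose \cite{BaezFong,Pollard}. We identify quadratic forms with symmetric matrices.

\begin{defn}
A \define{signed circuit} is a sum of elements of the forms $cs^j(y\pm y')^2$ and $cs^jy^2$, with some variables designated as terminals.
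\end{defn}

For example, $s^j$ times a diagonally dominant matrix is a signed circuit.

\begin{lem}\label{lem:basic}
(a) If $Y(s)u^2$ is the black box of a signed circuit with $N$ elements, then $Y$ is the admittance of a circuit with at most $2N$ elements.

(b) A finite non-zero pointwise limit, on $s>0$, of admittances of circuits with at most $N$ elements is again such an admittance.
\end{lem}

\begin{proof}
(a) Take two nodes $y^+,y^-$ for each variable, and a node $y_0$. For $(y-y')^2$ join $y^\pm$ to $y'^\pm$, for $(y+y')^2$ join $y^\pm$ to $y'^\mp$, and for $y^2$ join $y^\pm$ to $y_0$. The dissipation is convex and invariant under $(y^+,y^-,y_0)\mapsto(-y^-,-y^+,-y_0)$. With $u^\pm=\pm1$ its minimum is therefore $2Y$, so the admittance between $u^+$ and $u^-$ is $Y/2$. Double all element values.

(b) Pass to a subsequence with a fixed graph, fixed element types, and values converging in $[0,\infty]$. Delete the elements tending to $0$ and contract those tending to $\infty$.
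\end{proof}

\section{Responses}

A \define{response} is a symmetric rational matrix $Y(s)$ such that $x^TYx$ is positive-real for every real $x$. It has the Herglotz representation
\[ Y(s)=sC+\Gamma/s+\int\kappa(s,\omega)\,d\Sigma,\qquad \kappa(s,\omega)=\frac{s\omega}{s^2+\omega^2}, \]
with $C,\Gamma,\Sigma$ positive semidefinite. We call $sC+\Gamma/s$ the \define{pure part}. The measure $\Sigma$ consists of finitely many atoms and $\frac2\pi\rho\,dt$, where $\rho(\omega)=\re Y(i\omega)$ is the \define{density}. By a \define{measure} we always mean such a $\Sigma$ with $\rho$ of rank at most one, and we identify it with its integral. Its \define{degree} is that of a common denominator. If $\chi\geq0$ is a bounded even rational function of $\omega$, partial fractions show that $\chi\Sigma$ is a measure of degree at most $\deg\Sigma+\deg\chi$.

The \define{moments} are $M_p=\int\omega^pd\Sigma$. As far as they are finite, $\Sigma$ expands as $M_1/s-M_3/s^3+\cdots$ at infinity and as $M_{-1}s-M_{-3}s^3+\cdots$ at zero. Every statement below has a \define{mirror} under $s\mapsto1/s$, and can be rescaled by $Y(s)\mapsto\ell\,Y(s/\sigma)$.

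\begin{lem}\label{lem:extract}
Suppose $Y$ is a response with $Y_{00}\sim1/(sL)$ at infinity, and put $z=sL$. If $zY_{00}\not\equiv1$, then
\[ \widetilde Y=Y+\frac{z\,Y_{\cdot0}Y_{0\cdot}}{1-zY_{00}} \]
is a response whose density has the same rank. Attaching the impedance $z$ in series with terminal $0$ of $\widetilde Y$ gives $Y$.
\end{lem}

\begin{proof}
Adding $\eps I/s$ and taking a limit, we may assume $Y$ is invertible. For $s>0$ we have $Y^{-1}\geq e_0e_0^T/Y_{00}$. So the pole of $Y^{-1}$ at infinity dominates $sLe_0e_0^T$, and removing this term leaves a response. Its inverse is $\widetilde Y$. The densities are congruent, through the map from new to old terminal potentials.
\end{proof}

We call this \define{extracting} a series inductor. Its mirror extracts a series capacitor.

The \define{step} $T_\sigma(\omega)$ of order $N$ is the probability of more than $N$ successes in $2N+1$ trials with success probability $\sigma^2/(\sigma^2+\omega^2)$. It increases with $\sigma$, and differs from the indicator of $\omega<\sigma$ by at most $\sech^{2N}(t-\log\sigma)$. The order is $100$ unless we say otherwise.

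\section{Modes}

\begin{lem}\label{lem:modes}
Let $Y$ be a measure without atoms whose density vanishes at $0$ and $\infty$. Then $\rho(\omega)=\phi(i\omega)\phi(-i\omega)^T$ with $\phi=h/D$, where $D$ has degree $O(\deg Y)$ and roots in $\re s<0$, and $h$ is a vector of real polynomials, all even or all odd.

Given such a $\phi$, let $F$ be the part of $D$ with the parity of $h$, divided by the other part. Then $F=F_0+\sum_km_k\kappa(s,\omega_k)$ with $F_0$ pure and $m_k>0$, the vectors $\eps_k=\phi(i\omega_k)$ are real, and
\begin{equation}\label{eq:modes}
x^TYx=\min_v\Big[(1+F_0)v^2+\sum_km_k\kappa(s,\omega_k)(v-\eps_k\cdot x)^2\Big].
\end{equation}
\end{lem}

\begin{proof}
By the rank condition, $\rho=|f|^2h_0h_0^T/|D_0|^2$ on the imaginary axis, with $h_0$ even. Write $f=f_1f_2$, where $f_1$ has its roots on that axis and $f_2$ has them to its left. Take $h=h_0f_1f_2(s)f_2(-s)$ and $D=D_0f_2$.

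The expansion of $F$ is the theorem of Hermite--Biehler and Foster. Comparing residues shows that $J=\sum m_k\kappa\,\eps_k$ equals $(1+F)\phi$. With $K=\sum m_k\kappa\,\eps_k\eps_k^T$, the minimum in \eqref{eq:modes} is
\begin{equation}\label{eq:K}
K-\frac{JJ^T}{1+F}=K-(1+F)\phi\phi^T.
\end{equation}
The poles on the imaginary axis cancel, and the real part there is $JJ^*/|1+F|^2=\rho$. Hence \eqref{eq:K} equals $Y$.
\end{proof}

We call $v$ the \define{line} and the summands \define{modes}. To \define{mark} $\sigma>0$ is to multiply $h$ by $\sigma^2-s^2$ and $D$ by $(\sigma+s)^2$. This changes the modes but not $Y$. If $\sigma$ is marked $j\geq1$ times, then $F(\sigma)=1$, and $J$ and $K-Y$ vanish at $\sigma$ to orders at least $j$ and $2j$.

\chapter{Charges and reserves}\label{ch:charge}

The coefficients $\eps_k$ in \eqref{eq:modes} are transformer ratios. We now remove them at a price.

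\begin{defn}
A response $Y$ is \define{realizable with charge} $c_is$ at $x_i$ if $x^TYx+\sum c_isx_i^2$ is the black box of a signed circuit. Charges $c_i/s$ are defined likewise. A \define{reserve} is a term $csx^2$ or $cx^2/s$ which is available to pay charges of the same kind.
\end{defn}

Every realization in this chapter uses $O(1+\deg Y)$ elements. The implied constant depends only on the number of terminals and on the parameters in the statement. Constants in the \emph{charges} do not depend on the number of terminals.

Diagonal dominance gives our source of reserves:
\begin{equation}\label{eq:reserve}
\begin{gathered}
\text{if }\textstyle\sum|t_i|\le\frac12,\text{ then }s(x_0+\sum t_ix_i)^2\text{ is realizable with charge }2|t_i|s\text{ at }x_i,\\
\text{leaving a reserve }s/2\text{ at }x_0.
\end{gathered}
\end{equation}

\section{Weak responses}

\begin{lem}\label{lem:divider}
If $\sum_i|\eps_i|\le1$, the mode $m\kappa(s,\omega)(v-\eps\cdot x)^2$ is realizable with charge $2m|\eps_i|(1-|\eps_i|)\,s/\omega$ at $x_i$.
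\end{lem}

\begin{proof}
Minimize over $y$ the signed circuit
\[ \frac{m\omega}s(v-y)^2+\frac{ms}\omega\Big[\sum|\eps_i|(y-\sgn(\eps_i)x_i)^2+\big(1-\sum|\eps_i|\big)y^2\Big]. \]
The bracket equals $(y-\eps\cdot x)^2+\sum|\eps_i|x_i^2-(\eps\cdot x)^2$. We obtain the mode plus an excess, and the stated charge minus the excess is diagonally dominant.
\end{proof}

Setting $v=0$ and rescaling shows that atoms are realizable with total charge at most $2\sum_j\sqrt{(M_{-1})_{ii}(M_{-1})_{jj}}\;s$ at $x_i$. We may therefore ignore atoms in the two corollaries below.

Some $\eps_k$ can be huge even when $Y$ is small. We handle this by grouping modes. The weights $m_k$ form a Clark measure \cite{Clark}, and marking spreads it out.

\begin{lem}\label{lem:groups}
Let $Y$ be as in Lemma \ref{lem:modes}, with $\sum_i\sup_{\sigma>0}Y_{ii}(\sigma)^{1/2}$ at most a small absolute constant. Form a list containing the moduli of all roots of $D$, with multiplicity, and $O(1+\deg Y)$ further frequencies. Mark each entry eight times. Then the modes split into groups $B$, each within a factor $64$ of some $\sigma_B$, such that $Y$ is realizable with charge
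\[ C\sum_B\frac{\sqrt{m_B\mu_{Bi}}}{\sigma_B}\,s\quad\text{at }x_i,\qquad m_B=\sum_{k\in B}m_k,\quad\mu_{Bi}=\sum_{k\in B}m_k\eps_{ki}^2\lesssim m_B. \]
\end{lem}

\begin{proof}
We claim that if $\sigma$ is the frequency of a mode, then the modes in $[\sigma/8,8\sigma]$ have total weight at least $1/17$. Let $\psi=\sum\min(\sigma/p,p/\sigma)$, summed over the list. If $\psi\le\frac12$, then $\theta=\arg D(i\omega)$ satisfies $\sigma\theta'(\sigma)\le4\cdot17\psi$, and the mode itself has weight $2/(\sigma\theta'(\sigma))\geq1/17$. If $\psi>\frac12$, then $|D(-s)/D(s)|\le e^{-8}$ at $s=\sigma/2,\sigma,2\sigma$, so $|F-1|<10^{-3}$ there. With $y_k=\omega_k^2/\sigma^2$,
\[ 0.49\le\tfrac52F(\sigma)-F(\sigma/2)-F(2\sigma)=\sum_km_k\kappa(\sigma,\omega_k)\frac{45y_k}{2(1+4y_k)(4+y_k)}. \]
The fraction is at most $0.9$, and less than $0.09$ outside the window. The claim follows.

Choose a maximal set of mode frequencies $\sigma_B$ with mutual ratios above $64$, and assign each mode to the nearest one. Then $m_B\gtrsim1$. In \eqref{eq:modes} take $x=e_i$ and $s=\sigma_B$. The minimizer satisfies $v^2+\sum_Bm_k(v-\eps_{ki})^2\lesssim Y_{ii}(\sigma_B)$, whence $\mu_{Bi}\lesssim Y_{ii}(\sigma_B)m_B$.

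Fix a group and rescale so that $\sigma_B=1$ and $\sum_Bm_k\omega_k=1$. Put $g_k=\sqrt{m_k\omega_k}$, $(\beta_i)_k=g_k\eps_{ki}$ and $H=\operatorname{diag}(\omega_k^{-2})$. The group is the minimum over $y$ of
\[ s^{-1}\|y-vg\|^2+s\big(y-\textstyle\sum x_i\beta_i\big)^TH\big(y-\sum x_i\beta_i\big), \]
and $\sum\|\beta_i\|$ is small. Pass to the orthonormal Lanczos basis in which $g=e_1$ and $H$ is tridiagonal with negative off-diagonal entries. Then $H^{-1}$ has positive entries, and $\|H^{\pm1}\|\lesssim1$. Put $c_i=H\beta_i$ and
\[ d=H^{-1}\big(\textstyle\sum_i|c_i|+\gamma e_1\big), \]
with absolute values taken entrywise and $\gamma>0$ chosen so that $d_1=1$. Then $\|d\|\lesssim1$. We rescale each node by $y_l=d_lz_l$, just as a detailed balanced process is turned into a circuit in \cite{Pollard}. The first term is then a signed circuit, and
\begin{align*}
y^THy-2\sum_ix_i\,c_i\cdot y={}&\sum_l|H_{l,l+1}|d_ld_{l+1}(z_l-z_{l+1})^2+\gamma z_1^2\\
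&+\sum_{i,l}d_l|c_{il}|(z_l-\sgn(c_{il})x_i)^2-\sum_i(d\cdot|c_i|)x_i^2.
\end{align*}
A charge $C\|\beta_i\|s$ cancels the last sum and makes the matrix $(\beta_i^TH\beta_j)$ diagonally dominant.
\end{proof}

\begin{cor}\label{cor:weak}
Let $\tau_i=\int(\omega+\omega^{-3})\,d\Sigma_{ii}$. If $\sum\sqrt{\tau_i}$ is at most a small absolute constant, then $\Sigma$ is realizable with charge $C\sqrt{\tau_i}\,s$ at $x_i$.
\end{cor}

\begin{proof}
Put $1$ on the list. By \eqref{eq:K}, $K_{ii}-Y_{ii}$ is non-negative for $s>0$ and is $O(s^3)$ at zero. Hence $\sum_km_k\eps_{ki}^2(\omega_k^{-1}+\omega_k^{-3})\lesssim\tau_i$. By Cauchy--Schwarz the charge is at most $C\sqrt{F(1)\tau_i}\,s$.
\end{proof}

\begin{cor}\label{cor:bounded}
Let $\Sigma$ have at most three terminals, degree at most $d$, and density vanishing at $0$ and $\infty$. Then it is realizable with charge $C(d)\tr(M_{-1})\,s$ at each terminal.
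\end{cor}

\begin{proof}
Let constants depend on $d$, and assume $\tr M_{-1}=1$. Let $\sigma_l$ be the moduli of the non-zero zeros and poles of $\tr\rho$. Put $g_l=\sigma_l\omega^2/(\omega^2+\sigma_l^2)$ and $g=\sum g_l$. A unit interval at $\omega$ has mass $\lesssim\omega$, and away from the $\sigma_l$ the function $\tr\rho$ is comparable to an even monomial. So such an interval has mass $\lesssim g(\omega)$. Splitting $\Sigma$ into the measures $(g_l/g)\Sigma$ and rescaling, it suffices to prove a bounded charge when unit intervals have mass at most a small multiple of $\min(\omega^2,1)$.

Apply Lemma \ref{lem:groups}, listing also $1$ and the moduli of the non-zero roots of the non-zero entries of $h$. Groups with $\sigma_B\geq1$ cost $O(F(1))$ in total. There are $O(1)$ other groups.

At a marked $\sigma\le1$ the difference $K-Y$ has a double zero. So $\omega/(\sigma^2+\omega^2)^2$ has the same integral against $K$ and $Y$. This gives $\mu_{Bi}\lesssim\sigma^2$ for groups near $\sigma$, and $F(\sigma)=1$ gives $m_B\lesssim1$. These groups cost $O(1)$.

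Finally, let $B$ lie far from both adjacent marks $a<b$, allowing $a=0$. Then $m_B\lesssim\min(\sigma_B/a,b/\sigma_B)$. Well between the marks, a non-zero $\phi_i$ is close to a real monomial $cs^j$, and $|\phi_i|\lesssim|s|$. Since $\phi_i(i\omega_k)$ is real, $j$ is even. Thus $|\eps_{ki}|\lesssim a$ if $j\le0$, and $|\eps_{ki}|\lesssim\sigma_B^2/b$ if $j\geq2$. Either way the cost is $O(1)$.
\end{proof}

\section{One strong terminal}

The \define{norm} of terminal $i$ at $\sigma$ is $\int\big((\omega/\sigma)^6+(\sigma/\omega)^{7/2}\big)d\Sigma_{ii}$.

\begin{lem}\label{lem:strong}
For every $\beta>0$ there are $\eps,C>0$ with the following property. If the norms $\tau_i$ at $1$ satisfy $\tau_0\le1$ and $\sum_{i\neq0}\sqrt{\tau_i}\le\eps$, then $\Sigma$ is realizable with charge $\beta s$ at $x_0$ and $C\sqrt{\tau_i}\,s$ at each other $x_i$.
\end{lem}

\begin{proof}
Split $\Sigma$ by differences of steps of order $N$, placed at spacing $\delta$ in $|t|\le R$. Call a piece heavy if it is not one of the two outer pieces and its $00$ entry has mass at least $\gamma$. Choose $\delta$ small, then $R$ large, $\gamma$ small and $N$ large. For the sum of the other pieces, $\int(\omega+\omega^{-3})d\Sigma_{00}$ is as small as we wish, so Corollary \ref{cor:weak} realizes that sum.

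Rescale a heavy piece to mass $1$ and frequency $1$. The moments $M_{-3},\dots,M_5$ of its $00$ entry are $1+O(\delta)$. Extract a series inductor at $x_0$, creating a node $x_0'$. The new pure part is
\[ \frac{(M_1)_{00}^2}{(M_3)_{00}}\,s\Big(x_0'+\sum t_ix_i\Big)^2,\qquad t_i=\frac{(M_1)_{0i}}{(M_1)_{00}}=O(\sqrt{\tau_i}). \]
By \eqref{eq:reserve} this leaves a reserve $s/3$ at $x_0'$. The new moments $M_1$ and $M_{-3}$ are rational functions of the old $M_{-3},\dots,M_5$. Their $00$ entries vanish for a point mass, so they are $O(\delta)$. Their $ii$ entries are $O(\tau_i)$. Corollary \ref{cor:weak} applies, and the reserve pays its charge at $x_0'$.
\end{proof}

\section{Flat responses}

A density which is nearly constant over a very long range cannot be divided into boundedly many narrow pieces. It needs separate treatment. Given $a<b$, write $e=a/|s|+|s|/b$.

\begin{lem}\label{lem:flat}
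Let $\Sigma$ have terminals $0,1,2$. Let $t_0=1$ and $t_1,t_2\in(0,1]$. Suppose the measure $\Sigma_{ij}/(t_it_j)$ satisfies:
\begin{enumerate}
\item it has no atoms in $[a,b]$, and its density extends to an even analytic function $e_0e_0^T+O(e^2)$ on $a\le|s|\le b$;
\item the integral of $1/e^{20}$ against it outside $[a,b]$ is $O(1)$.
\end{enumerate}
If $b/a$ is large enough, there is an even rational $g$ of bounded degree, with $0\le g\le1$ and $1-g\lesssim e^4$, such that $g\Sigma$ is realizable with no charge at $x_0$ and charge $Ct_i(a/s+s/b)$ at $x_1,x_2$.
\end{lem}

\begin{proof}
\step{A model}
Let $y_0$ be the scalar measure with density $(1+\omega^2)^{-20}$. For a large constant $\Lambda$ put
\[ y(z)=\frac1{\sqrt2z+1/(cz+y_0(z/\Lambda))},\qquad
g=\re y=\frac{(1+\xi^2/\Lambda^2)^{-20}}{|1+\sqrt2z(cz+y_0(z/\Lambda))|^2}\quad(z=i\xi). \]
Choose $c=1/\sqrt2+O(1/\Lambda)$ so that $1/g$ has no $\xi^2$ term. As $\Lambda\to\infty$, $1/g\to1+\xi^4$ uniformly on compact subsets of $\mathbb C$. Also $g<1$ for large real $\xi$, uniformly in $\Lambda$, because $y_0$ is bounded. Hence $0\le1-g\lesssim\xi^4$.

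Put $a'=Ha$, $b'=b/H$ and $z=s/b'+a'/s$, and assume $b/a\geq H^3$. Write $q=a'/\omega+\omega/b'$, so that $q^2=\xi^2+4a'/b'$. Fix a large $q_1\geq\Lambda$. Below, $o(1)$ refers to $H\to\infty$.

\step{Comparison with the model}
Work with the normalized measure. Let $Y$ be $g$ times this measure, and let $\Delta=Y-y(z)e_0e_0^T$. By (1), (2) and the decay of $g$, the moments of $\Delta$ are $o(b'^p)$ for $1\le p\le9$ and $o(a'^p)$ for $-9\le p\le-1$. For $q\le2q_1$, $\re\Delta$ and its $t$-derivative are $o(q^2)$. The imaginary part is, up to sign, the principal value convolution of the real part with $1/(\pi\sinh t)$. So it is $o(q)$ for $q\le q_1$.

Extract a series inductor and a series capacitor at terminal $0$. Their total impedance is $\zeta=\sqrt2z+o(q)$. By the moment estimates and \eqref{eq:reserve}, the new pure part gives a reserve $cz/3$ at the new node, with acceptable charges at $x_1,x_2$. The new measure $\Sigma'$ has $M_3\lesssim b'^3$ and $M_{-3}\lesssim a'^{-3}$. The old potential is $(x_0'+\zeta\sum_{i\neq0}Y_{0i}x_i)/(1-\zeta Y_{00})$. Since $\zeta$ and the imaginary part of $y$ are $O(q)$, the quantity $|1-\zeta Y_{00}|^2$ differs from its model value by $o(q^2)$. Hence for $q\le q_1$ there are no atoms, and
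\[ \sqrt{\rho'_{00}}=(1+\xi^2/\Lambda^2)^{-10}+o(q^2),\qquad\sqrt{\rho'_{ii}}=o(q^2)\quad(i=1,2). \]

\step{Realization}
Let $f=1/(1+3(q/q_1)^4\tr\rho')$, and first consider the density $f\rho'$. For $q>q_1$ we have $\sum_i\sqrt{f\rho'_{ii}}\le1$. For $q\le q_1$ this sum is at most $1+o(a'/b')$, and we divide out that constant. Restore the factors $t_i$ and apply Lemma \ref{lem:modes}, marking $a'/\Lambda$ and $\Lambda b'$. Every mode satisfies
\[ \sum_i|\eps_{ki}|\le1,\qquad1-|\eps_{k0}|\lesssim\min(1,q^2/\Lambda^2),\qquad|\eps_{ki}|\lesssim t_i\min(1,q^2/\Lambda^2)\quad(i=1,2), \]
with absolute constants. Use Lemma \ref{lem:divider} above $\sqrt{ab}$ and its mirror below. Since $F=1$ at the two marks, the total charge at terminal $i$ is at most $Ct_iz/\Lambda$. For $i=0$ this is less than $cz/6$ when $\Lambda$ is large.

Split the rest of $\Sigma'$ by $T_{\sqrt{ab}}$. We have $1-f\lesssim(q/q_1)^4$ for $q\le q_1$, and the bounds on $M_{\pm3}$ control $q>q_1$. So the quantities $\tau_i/t_i^2$ of Corollary \ref{cor:weak}, for the upper part at scale $b'$, are $O(q_1^{-2})$. The same holds in mirror form for the lower part at scale $a'$. For large $q_1$ the remaining reserve pays for both.
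\end{proof}

\chapter{Cutting open circuits}\label{ch:cut}

Splitting a measure into $n$ pieces by steps would cost $n^2$ elements, since each piece inherits the whole degree. We now give two decompositions whose total degree stays linear. The first is an argument of Carath\'eodory type. The second repeats Cauer's extraction along a chain, in the spirit of the quotient-difference algorithm \cite{Rutishauser}.

\section{Sharing the modes}

A scalar measure $\nu$ without atoms is \define{admissible} if its density vanishes at $0$ and at $\infty$ to orders which are twice an odd number and exceed $400$. Then $h$ is odd, $D$ has even degree, and $F_0=0$. We call its terminal $u$.

\begin{lem}\label{lem:share}
Let $\nu$ be admissible. Let $\chi_i\geq0$ be linear combinations of $1$ and steps with $\sum\chi_i=1$, and let the frequency of each step of order $N$ be marked at least $2N+1$ times. Then the weights can be divided among groups, $m_k=\sum_im_{ik}$ with $m_{ik}\geq0$, so that for odd $|p|\le103$,
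\[ \sum_km_{ik}\eps_k\omega_k^p=0,\qquad\sum_km_{ik}\eps_k^2\omega_k^p=\int\chi_i\omega^pd\nu,\qquad\sum_km_{ik}\omega_k^p=\sum_k\chi_i(\omega_k)m_k\omega_k^p. \]
We may also impose any conditions of the forms $m_{ik}=\chi_i(\omega_k)m_k$, or $K_i(\sigma)=\int\chi_i\kappa(\sigma,\omega)d\nu$ with $\sigma$ marked. Here $F_i,J_i,K_i$ are the sums $F,J,K$ for group $i$. The number of non-zero $m_{ik}$ is at most the number of modes plus the number of conditions.
\end{lem}

\begin{proof}
The choice $m_{ik}=\chi_i(\omega_k)m_k$ satisfies every condition. Indeed, by partial fractions each test function is a combination of odd powers of $\omega$ and of functions $\omega/(\sigma^2+\omega^2)^j$. These read off Taylor coefficients at $0$, $\infty$ and the marks, where $J$ and $K-Y$ vanish to sufficient order. So the solutions form a non-empty polytope. Take a vertex.
\end{proof}

Extracting a series impedance $z$ at $u$ from one group creates a node $x_i$, which we call a \define{hub}. The group becomes
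\begin{equation}\label{eq:hub}
K_i'=\frac{K_i}{1-zK_i},\qquad J_i'=\frac{J_i}{1-zK_i},\qquad F_i'=F_i+\frac{zJ_i^2}{1-zK_i}.
\end{equation}
This is a reserve at $x_i$ plus new modes $\kappa(s,\omega)(gv-bx_i)^2$, at most a constant times as many as before. Because $J_i$ vanishes to high order at both ends, the moments with odd $|p|\le99$ vanish for $J_i'$ and agree for $F_i'$ and $F_i$.

\section{Cutting the line}

Consider $v^2$ plus a sum of modes $\kappa(s,\omega)(gv-b\cdot x)^2$. Choose \define{cuts} $\sigma_1<\dots<\sigma_m$. They separate \define{blocks} $0,\dots,m$, with block $j$ lying after $\sigma_j$. Distribute the modes in any way among the inner blocks $1,\dots,m-1$. The \define{one-sided moments} at $\sigma_k$ of a quantity $q$ attached to the modes are
\[ \sum_{\text{blocks }<k}q\,(\omega/\sigma_k)^p,\qquad\sum_{\text{blocks }\geq k}q\,(\sigma_k/\omega)^p\qquad(p=1,3,\dots,99). \]
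Declare each $x_i$ to be \define{capacitive} or \define{inductive}.

\begin{lem}\label{lem:cut}
Suppose the one-sided moments at $\sigma_k$ of $g^2$ are at most $C_0$, and those of $gb_i$ are at most $\vartheta_{ki}$ in modulus, with $\vartheta_{ki}\neq0$ for at most one $i$. Suppose the ratios $\varrho_k=\sigma_k/\sigma_{k+1}$ are small enough. Let \define{levels} $\ell_k$ satisfy $\varrho_k^4\le\ell_{k+1}/\ell_k\le\varrho_k^{-4}$, with $\vartheta_{ki}^2/\ell_k$ small enough. Then the minimum over $v$ equals the minimum, over new nodes $w_1,\dots,w_m$, of a pure part plus measures $\Sigma^{(0)},\dots,\Sigma^{(m)}$ such that:
\begin{enumerate}
\item $\Sigma^{(j)}$ has degree $O(1+\text{number of modes in block }j)$. It involves only $w_j$, $w_{j+1}$, and those $x_i$ which occur in these modes or have $\vartheta_{ji}+\vartheta_{j+1,i}>0$.
\item For an inner block and odd $|p|\le37$, the moment $M_p$ is $O(\ell_k\sigma_k^p)$ at $w_k$, and at $x_i$ it is
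\[ O\Big(\sum_{\text{block }j}b_i^2\omega^p+\vartheta_{ji}^2\sigma_j^p+\vartheta_{j+1,i}^2\sigma_{j+1}^p\Big). \]
\item The pure part is realizable with $O(m)$ elements and leaves a reserve $c\ell_k(s/\sigma_k+\sigma_k/s)$ at $w_k$. It charges a capacitive $x_i$ by $C\sum_k\vartheta_{ki}\sqrt{\ell_k}\,s/\sigma_k$, and an inductive one by the mirror amount.
\end{enumerate}
All constants depend only on $C_0$.
\end{lem}

\begin{proof}
Write $1=\sum R_j$, where $R_j$ has density $T_{\sigma_{j+1}}-T_{\sigma_j}$, with $T_{\sigma_0}=0$ and $T_{\sigma_{m+1}}=1$. Add $R_jv^2$ to block $j$, which becomes $Y_jv^2-2vJ_j\cdot x+x^TK_jx$. View the blocks as a chain joined by wires. At a given cut let $Y_L,J_L,Y_R,J_R$ be the sums over the two sides. The real part of $Y_L$ vanishes to order at least $200$ at infinity, and that of $Y_R$ does so at zero.

\step{Moves}
At every cut perform the following two moves. Neither changes the black box of the chain.
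\begin{itemize}
\item[(a)] Extract the series inductor from the left side and attach it to the right side.
\item[(b)] The left side now has a pole at infinity. Transfer to the right side the term $sC(v-\tau\cdot x)^2$ which accounts for the $v$-row of that pole.
\end{itemize}
Do this ten times. Then do the mirror moves, from right to left, ten times. Call the resulting potential at the cut $w$.

Rescale the cut to $\sigma=1$. The moments of $Y_L$ and $Y_R$ are bounded, and each measure has density at least $\frac12$ on a fixed interval. So the moments lie in a compact subset of the interior of the moment cone. Every point of that set comes from measures of infinite support, for which no move degenerates. The element values depend continuously on the moments, so they are bounded above and below. Each $\tau_i$ is linear in the one-sided moments of $gb_i$, so it is $O(\vartheta_i)$.

\step{Each block remains a response}
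Perform a move from left to right. In (a), a block first receives an inductor at its left terminal $l$, so $Y_{ll}=O(1/s)$. The part of the chain further left now has admittance $Y_*\asymp s$. The admittance of the whole left side at the right terminal $r$ is
\[ Y_{rr}-Y_{rl}^2/(Y_{ll}+Y_*)=(1+o(1))Y_{rr}, \]
because $Y_{rl}^2\le Y_{ll}Y_{rr}$. So Lemma \ref{lem:extract} extracts the required inductor from this block alone. In (b), once the block has received its term, the residue at infinity of the left side has the same $r$-row as the block's residue minimized over $l$. So the block's residue dominates the term to be removed. The mirror moves are treated from right to left.

\step{A formula for the blocks}
Let $I$ be the original current into the left side. The moves give $w=P\,(I+Xv-Q\cdot x)$, where $P$ is an odd Laurent polynomial and $PX$, $PQ$ are even ones. They add a form
\[ Xv^2-2v(w/P+Q\cdot x)+\Omega(w,x) \]
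with odd coefficients to the block on the left, and its negative to the block on the right. Use primes for the left cut of block $j$. Eliminating $v$, the block becomes
\begin{equation}\label{eq:block}
-\frac{\big(w/P-w'/P'+(J_j+Q-Q')\cdot x\big)^2}{Y_j+X-X'}+x^TK_jx+\Omega-\Omega'.
\end{equation}
This gives (1), and shows that the density has rank one.

With $\sigma=1$ we claim
\begin{equation}\label{eq:orders}
\begin{aligned}
|P|&\asymp s^{19},&|Y_L+X|&\asymp s^{-39},&J_L+Q&=O(\vartheta s^{-19})&&(s\to\infty),\\
|P|&\asymp s^{-19},&|Y_R-X|&\asymp s^{39},&J_R-Q&=O(\vartheta s^{19})&&(s\to0).
\end{aligned}
\end{equation}
The lowest coefficient of $P$ is a product of element values. The highest is such a product times $1-C\sum1/C_i$, where $C$ is the last capacitor moved in (b) and the $C_i$ are the series capacitors. This factor is positive, because the final right side has impedance $(1/C-\sum1/C_i)/s+o(1/s)$, and a non-zero positive-real function cannot be $o(1/s)$.

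Next, $P(Y_L+X)$ is the ratio $w/v$ when $x=0$ and $I=Y_Lv$. Each move (a) multiplies this ratio by a factor $\asymp s^{-2}$, and the mirror moves multiply it by $1+o(1)$. Finally $-P(J_L+Q)\cdot x$ is the value of $w$ when $v=0$. It stays bounded, since the current is $O(1/s)$ before each move (a). The second line of \eqref{eq:orders} follows in the same way. By compactness, the first forty coefficients of all these expansions obey uniform bounds.

The denominator in \eqref{eq:block} is
\[ (Y_L+X)-(Y_L'+X')=(Y_R'-X')-(Y_R-X), \]
and the coefficient of $x$ has two similar expressions. So at infinity the fraction is $s/\sigma_{j+1}$ times a series in $\sigma_{j+1}/s$. Its coefficients carry a factor $O(1)$ for each $w$, $O(\varrho_j^{19})$ for each $w'$, and $O(\vartheta_{j+1,i}+\varrho_j^{19}\vartheta_{ji})$ for each $x_i$. The forms $\Omega$ and $\Omega'$ have bounded expansions at their own scales. The mirror statements hold at zero. Replacing $w_k$ by $\sqrt{\ell_k}\,w_k$ gives (2).

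\step{The pure part}
Before rescaling, shift each $w_k$ by $O(\vartheta_{ki})x_i$. This changes $Q_i$ by a multiple of $1/P$. For capacitive $x_i$ choose the shift to cancel the $s^{19}$ term of $J_R-Q$ at zero, and for inductive $x_i$ make the mirror choice. The forms $\Omega$ cancel in the sum over blocks. So the pole at infinity is
\[ \sum_k\frac{c_ks}{\sigma_k}\Big(w_k+O(\varrho_{k-1}^{19})w_{k-1}+\sum_iO(\vartheta_{ki}+\varrho_{k-1}^{19}\vartheta_{k-1,i})x_i\Big)^2, \]
with $|c_k|\asymp1$ and only capacitive $x_i$ present. The sum is positive semidefinite and the linear forms are independent, so $c_k>0$. Rescale and apply \eqref{eq:reserve}. The charges between neighboring $w_k$ are small fractions of their reserves. The pole at zero is the mirror case.
\end{proof}

An \define{end piece} at $\sigma_j$ is a measure $\chi\Sigma^{(j)}$ with $0\le\chi\le T_\sigma$ and $\sigma\le\sqrt{\sigma_j\sigma_{j+1}}$. End pieces at $\sigma_{j+1}$ are defined in mirror fashion. By (2), in either the norm at $\sigma_j$ or its mirror,
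\begin{equation}\label{eq:end}
w_j\text{ has norm }O(\ell_j),\qquad w_{j+1}\text{ has norm }O(\varrho_j^{15}\ell_{j+1}).
\end{equation}
Suppose the hubs present are all of one kind, with norms $\tau_i$, and that $\sum\sqrt{\tau_i/\ell_j}$ is small. Then Lemma \ref{lem:strong} realizes the end piece. It uses only a small fraction of the reserves at $w_j$ and $w_{j+1}$, and charges $x_i$ by $C\sqrt{\ell_j\tau_i}\,s/\sigma_j$ or the mirror amount.

\chapter{Synthesis of linear size}\label{ch:linear}

Let $\nu$ be admissible of degree $O(n)$, with density $r$. Put $\psi(t)=\sum\exp(-|t-\log|z||)$, summed with multiplicity over the non-zero zeros and poles $z$ of $r$. Then $\int\psi\,dt=O(n)$ and $\log\psi$ is $1$-Lipschitz. So $O(n)$ unit intervals cover $\{\psi\geq1/100\}$. We call the components of their complement \define{gaps}. On each gap, $r$ is within a factor $2$ of an even monomial $G\omega^{2j}$.

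Gaps may be arbitrarily long. We first treat measures which are small in their gaps, and then the long stretches on which $r$ is nearly constant.

\section{Measures without plateaus}

\begin{prop}\label{prop:A}
There is an absolute $\eta>0$ with the following property. Let $\nu$ be admissible of degree $O(n)$, and let $A_0$ be a union of $O(n)$ unit intervals such that
\begin{equation}\label{eq:light}
r(e^t)\le\eta\int_{A_0}e^{-7|t-t'|/4}\,d\nu(t')\qquad(t\notin A_0).
\end{equation}
Then $\nu$ is the black box of a signed circuit with $O(n)$ elements.
\end{prop}

\begin{proof}
Enlarge $A_0$ so that its complement lies in the gaps. We choose absolute constants in this order: $W$ large, $\alpha$ small, $\lambda$ large, $\delta$ small with $W/\delta$ an integer, then $N$, $R$, $\Lambda$ large, and finally $\eta$ small. In this proof $\lesssim$ may depend on $W$ and $\alpha$ only.

\step{Blocks}
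Tile the $t$-axis by intervals of length $W$. Let $A$ be the union of the tiles within distance $\Lambda$ of $A_0$. Divide $A$ into \define{cells} of length $\delta$. For a cell with center $t_l$, let $\chi_l$ be the difference of the steps of order $N$ at its ends, and let $\mu_l=\int\chi_ld\nu$. Define the envelope
\[ E(t)=\max_l\ \mu_l\exp\big(-|t-t_l|-\tfrac12|A\cap[t,t_l]|\big). \]
Then $\log E$ is $\frac32$-Lipschitz. Since $\frac74>\frac32$, \eqref{eq:light} gives
\begin{equation}\label{eq:mass}
\nu[t,t+1]\lesssim E(t)/\delta,\qquad r(e^t)\lesssim\eta E(t)/\delta\quad(t\notin A_0).
\end{equation}

The \define{owner} of a tile is the first cell attaining the maximum at the tile's center. Each owner satisfies $\mu_l=E(t_l)$. It also owns every tile whose center lies between $t_l$ and the center of a tile it owns. So its tiles form at most two intervals, which we call \define{spans}: a capacitive one with centers at most $t_l$, and an inductive one with centers above $t_l$. Each component of the complement of $A$ has at most two owners.

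Discard all tiles beyond two very distant points. Consider those remaining tiles outside $A$ whose two neighbors are also outside $A$, have the same owner, and have not been discarded. Merge each maximal run of them into a \define{long block}. Every other tile is a \define{short block}. There are $O(n)$ blocks, and every span begins and ends with a short one. The ends of the blocks are our cuts, and we mark them. We take the levels $\ell_k=\lambda E(\log\sigma_k)$.

\step{Hubs}
Call a cell \define{heavy} if $\mu_l\geq\delta^{3/2}E(t_l)$. We apply Lemma \ref{lem:share} with one group for each span and one for each heavy cell.
\begin{itemize}
\item For a span with owner $o$, take the difference of the steps of order $N$ at its ends, subtract the $\chi_l$ of its heavy cells, and add $\alpha\chi_o$. At the two outermost ends use $0$ and $1$ in place of steps. Impose the condition on $K_i(\sigma)$ at the cuts of the span.
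\item For a heavy cell, take what remains of $\chi_l$.
\end{itemize}
This produces $O(n)$ modes. A heavy cell has the kind of the span containing it. From each capacitive group extract a series inductor, and from each inductive group a series capacitor. We describe the capacitive case. Its reserve is $sM_1^2/M_3$. The moments $M'_{-5},\dots,M'_7$ of the new modes at the hub are rational functions of $M_{-5},\dots,M_{11}$, and they vanish for point masses.

Suppose the group of a heavy cell has mass $S$. After rescaling, its moments are within $O(\delta^2)$ of those of the point mass at its mean. So at its own scale $\sigma$, its hub has norm $\lesssim\delta^2S$ and reserve $\asymp Ss/\sigma$. We put all its modes in the block containing the cell. Its $\vartheta_{ki}$ all vanish.

We sort the modes of a span by frequency among the blocks of that span. Those beyond either end go in the end block. Its $\vartheta_{ki}$ vanish except at cuts inside the span.

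\step{Estimates for a capacitive span}
Apart from $\alpha\chi_o$, the measure $\chi_i\nu$ gives $[t,t+1]$ a mass $\lesssim\delta^{1/2}E(t)e^{-100\dist(t,\text{span})}$. Put $\hat c=E(t)e^{-t}$. Moving left along the span, $\hat c$ decays at rate $\frac12$ in $A$ and is constant on long blocks. Write $\hat c_j$ for its value at the center of block $j$. Then
\begin{equation}\label{eq:sum}
\sum_j\hat c_j\lesssim\hat c(t_o).
\end{equation}
Over an interval in a gap, the integral of $r\omega^p\,dt$ with $p$ odd is bounded by a constant times the values of $r\omega^p$ at the ends. So long blocks contribute no factor depending on their length.

As $\delta\to0$, the rescaled moments $M_{-1},\dots,M_{11}$ therefore approach those of a point mass at $t_o$. The reserve is $\asymp\hat c(t_o)s$, and the rescaled $M'_{-1}$ and $M'_7$ tend to zero. If the span has bounded length, so does $M'_{-5}$. In general, expanding \eqref{eq:hub} with $z=sL$ gives
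\[ M'_{-3}=M_{-3}-LM_{-1}^2\geq0,\qquad M'_{-5}=M_{-5}-2LM_{-1}M_{-3}+L^2M_{-1}^3\le M_{-5}. \]
Hence $M'_{-5}\lesssim E/\sigma^5$, evaluated at the left end $\sigma$ of the span.

Let $c_j=\sum b^2/\omega$ over the span's modes in block $j$. At a cut $\sigma$ we have $K_i'(\sigma)\geq K_i(\sigma)$, and the two functions have the same slope at zero. Therefore
\[ \sum\frac{b^2}\omega\frac{\sigma^2}{\sigma^2+\omega^2}\le\int\frac{\chi_i}\omega\frac{\sigma^2}{\sigma^2+\omega^2}\,d\nu. \]
This gives $c_j\lesssim\hat c_j$. By \eqref{eq:mass}, it also makes $c_j/\hat c_j$ as small as we wish within distance $\Lambda/2$ of a long block, through the choice of $\Lambda$ and $\eta$.

A cut $\sigma$ inside the span lies below $t_o$, so $1-\sigma LK_i(\sigma)\geq\frac14$. Since $J_i^2\le F_iK_i$, \eqref{eq:hub} gives $F_i'(\sigma)\le4F(\sigma)=4$. Apply Cauchy--Schwarz to each block, and then to the sum over blocks. With $d_{jk}$ the distance from block $j$ to cut $k$, we can take
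\[ \vartheta_{ki}^2\lesssim\sigma_k\Big(\sum_j\sqrt{c_j}\,e^{-d_{jk}/2}\Big)^2\lesssim\sigma_k\sum_jc_je^{-3d_{jk}/4}\lesssim E(\log\sigma_k). \]
The ratio $\vartheta_{ki}^2/E$ tends to zero with $\delta$ at bounded distance from $t_o$. At the ends of a long block it is as small as we wish.

\step{Cutting}
We must check that $C_0$ in Lemma \ref{lem:cut} is independent of $W$. A span straddling $\sigma_k$ contributes at most $2F_i'(\sigma_k)\le8$. The groups wholly to its left have cutoffs summing to at most $T_{\sigma_k}+2\alpha T_{\sigma_ke^W}$, with steps of order $N$. For small $\alpha$ they contribute $O(F(\sigma_k))=O(1)$. The right side is the same. At the first cut some modes may lie on the wrong side. But this cut is far from all but a sparse set of marks, so $\arg D(i\omega)\le C\omega/\sigma_1$. Hence there are no modes below $\sigma_1/C$, and the bound persists. The last cut is the mirror case.

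Thus Lemma \ref{lem:cut} applies. The two outer measures are scalar and of bounded degree, so Bott and Duffin's theorem realizes them. In each inner block all hubs have the kind of its span.

\step{Short blocks}
Split each into two end pieces. The square roots of the norms of its heavy cells sum to $\lesssim\delta^{-1}\cdot\delta\sqrt E$, and the hub of its span has norm $\tau_j\lesssim E$. For large $\lambda$ both pieces are therefore realizable, as explained after \eqref{eq:end}.

A heavy cell is charged $\lesssim\sqrt{\lambda E\delta^2S}\,s/\sigma\lesssim\sqrt\lambda\,\delta^{1/4}Ss/\sigma$, which its reserve pays. The hub of a span is charged in total, including the charge from the pure part,
\[ \lesssim\sqrt\lambda\,s\Big(\sum_j\hat c_j\sqrt{\tau_j/E}+\sum_k\hat c(\log\sigma_k)\,\vartheta_{ki}/\sqrt E\Big). \]
The ratios here are bounded, and tend to zero with $\delta$ at bounded distance from $t_o$. The sum \eqref{eq:sum} has uniformly small tails. So for small $\delta$ this is a small fraction of the reserve.

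\step{Long blocks}
The degree of a long block is bounded by some $d=d(\delta,N)$. Indeed, $\arg D(i\omega)$ changes by a bounded amount across it, because $\psi$ is small there and the marks have bounded density. The modes after extraction interlace with those before, up to $O(1)$ exceptions.

Remove two end pieces by steps at distance $R$ from the ends, or at the midpoint if the block is shorter than $2R$. The hub's norm in them, relative to $E$, is as small as we wish. So they are realizable as before. In the middle piece, Lemma \ref{lem:cut}(2) gives $\tr M_{-1}\lesssim\lambda e^{-R}\hat c$ once $\Lambda$ and $\eta$ are chosen. Corollary \ref{cor:bounded} realizes it with charge an arbitrarily small multiple of $\hat c\,s$, by the choice of $R$. Both adjacent $w_k$ have reserves of order $\lambda\hat c\,s$, and the hub can pay by \eqref{eq:sum}.

Every block has boundedly many terminals, and the degrees sum to $O(n)$. Gluing all the pieces proves the proposition.
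\end{proof}

\section{Plateaus}

Fix $K_0\geq1$. A \define{plateau} with margin $D_0$ is a range $[a,b]$ of length at least $D_0$ whose $D_0$-neighborhood lies in a gap where $r$ is within a factor $2$ of a constant $G$, and on which neighborhood
\[ \int e^{-7|t-t'|/4}\,d\nu(t')\le K_0G. \]

\begin{prop}\label{prop:B}
Let $\nu$ be admissible of degree $O(n)$, and let $[a_j,b_j]$ be plateaus in distinct gaps. Put $\pi_0=\sum_j(T_{b_j}-T_{a_j})$. If $D_0$ is large enough in terms of $K_0$, then $\pi_0^2\nu$ is the black box of a signed circuit with $O(n)$ elements.
\end{prop}

\begin{proof}
\step{Hubs and cuts}
Take $\phi$ for $\nu$ and multiply it by $\pi_0$, read as a function of $s=i\omega$. Mark each $a_j$ and $b_j$ $202$ times. This cancels the poles of $\pi_0$ in the right half-plane, and gives a $\phi$ for $\pi_0^2\nu$.

Place cuts midway between consecutive plateaus, and two more very far away. Mark them all. Let $\Delta\geq D_0$ denote the distance from a cut to its adjacent plateaus. The values $G$ on its two sides differ by a factor at most $\exp(4\Delta)$. Take either value as its level.

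Apply Lemma \ref{lem:share} with one group for each plateau, using the steps at the inner cuts. Impose the conditions on $K_j(a_j)$ and $K_j(b_j)$. Also fix group $j$'s share of the mode $\omega_*$ found below. Drop the index from $a_j,b_j,G_j$. For odd $1\le p\le41$, the group has $M_p\asymp Gb^p$ and $M_{-p}\asymp Ga^{-p}$, with absolute constants.

Extract $z=s/M_1+1/(sM_{-1})$. By \eqref{eq:hub}, the hub gets a reserve $\asymp G(a/s+s/b)$, and its new moments up to order $37$ obey the same upper bounds. Put the whole group in block $j$. As in Proposition \ref{prop:A}, Lemma \ref{lem:cut} applies, now with every $\vartheta_{ki}=0$.

\step{The block is flat}
Write $e=a/|s|+|s|/b$ and work in an annulus $Ca\le|s|\le b/C$. There $h$ and $D$ are monomials times $1+O(e)$. Since $|\phi|^2\asymp G$, they have the same odd exponent, so $1/F=O(e)$. Now $1/F$ is lossless, hence monotone along the imaginary axis, so $F$ has at most one mode there. Since $F(a)=F(b)=1$, the other modes contribute $O(e)$ on a slightly smaller annulus. So there is exactly one, at $\omega_*$, and its ratio satisfies $\eps^2\asymp G$.

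Let $f$ be the group's share of its term in $F$. Then $|f|\gtrsim1/e$, and
\[ F_j=f+O(e),\quad J_j=\eps f+O(\sqrt G\,e),\quad K_j=\eps^2f+O(Ge),\quad z=O(e/G). \]
The denominator in \eqref{eq:block} is $\mathcal N=1+F_j'+O(e)$. Substituting \eqref{eq:hub} gives $(1-zK_j)\mathcal N=f(1+O(e))$. Hence
\[ J_j'/\mathcal N=\eps(1+O(e)),\qquad1/\mathcal N=O(1). \]
The hub's density is thus an even analytic function $\eps^2(1+O(e))$. By its Laurent series it equals $G'(1+O(e^2))$ on a smaller annulus, with $G'\asymp G$. Entries involving $w_j$ carry a factor $O(\sqrt{\ell_j}(\sigma_j/|s|)^{19})$, and similarly for $w_{j+1}$.

Together with Lemma \ref{lem:cut}(2), this verifies the hypotheses of Lemma \ref{lem:flat} for $\Sigma^{(j)}/G'$, with $t_i=\exp(-8\Delta)$ for each of the two cuts. So $g\Sigma^{(j)}$ is realizable, using a fraction $O(\exp(-3\Delta))$ of the reserve at each cut.

\step{The remainder}
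Split $(1-g)\Sigma^{(j)}$ into four pieces by steps at $\sqrt{\sigma_ja}$, $\sqrt{ab}$ and $\sqrt{b\sigma_{j+1}}$. The last is an end piece in which the hub has norm $O(G\exp(-15\Delta))$, so it is realizable with negligible charge at the hub.

In the third piece the hub has norm $O(G)$ at $b$, because $1-g\lesssim e^4$ and $4>7/2$. As in \eqref{eq:end}, the norm of each $w_k$ there is $O(\ell_k\exp(-15|\log(\sigma_k/b)|))$. Lemma \ref{lem:strong} applies with the hub as the strong terminal, and all charges are small fractions of the reserves. The first two pieces are the mirror cases.
\end{proof}

\section{The synthesis theorem}

\begin{thm}\label{thm:main}
There is an absolute constant $C$ such that every positive-real rational function of degree $n\geq1$ is the impedance of a circuit with at most $Cn$ resistors, inductors and capacitors. Every such circuit has at least $n$ elements.
\end{thm}

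\begin{proof}
The lower bound is the classical fact that the degree is at most the number of inductors and capacitors; see \cite{Hughes}.

Let $Y=1/Z$. Its pure part and atoms are realized by $O(n)$ inductors and capacitors in parallel branches. If nothing remains, we are done. Otherwise multiply the remaining density by
\[ \Big(\frac{\omega^2}{\omega^2+\eps^2}\Big)^{Q_1}(1+\eps^2\omega^2)^{-Q_2},\qquad Q_1,Q_2\in\{201,202\}, \]
with parities chosen to make it admissible. The original measure is the limit as $\eps\to0$. By Lemma \ref{lem:basic}, it suffices to realize an admissible $\nu$ by a signed circuit with $O(n)$ elements.

Let $I$ be a gap on which $r$ is within a factor $2$ of a constant $G$. By convexity,
\[ I'=\Big\{t\in I:\int_{\mathbb R\setminus I}e^{-7|t-t'|/4}d\nu\le K_0G/2\Big\} \]
is an interval. If its length is at least $3D_0$, trim $D_0$ from each end. For large $K_0$ this gives a plateau. Proposition \ref{prop:B} realizes $\pi_0^2\nu$ for these plateaus.

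It remains to check \eqref{eq:light} for $\nu_1=(1-\pi_0^2)\nu$, which is admissible of degree $O(n)$. Let $A_0$ consist of the complement of the gaps and the $L$-neighborhoods of all ends of gaps and of the intervals $I'$, with $L\gg D_0$. The density $r_1$ of $\nu_1$ is at least $r/2$ at distance $1$ or more from the plateaus. Let $t\notin A_0$.
\begin{itemize}
\item If $t$ lies in a plateau, then $r_1$ decays at rate $200$ from the ends of that plateau. Just outside it, $r_1\asymp G$.
\item If $t$ lies in a gap with a non-constant monomial, then $r$ decays at rate at least $2>7/4$ from one end of that gap.
\item Otherwise $t\in I\setminus I'$, so $r(e^t)\le(4/K_0)\int_{\mathbb R\setminus I}e^{-7|t-t'|/4}d\nu$. On every other gap the integrand is comparable to an exponential with rate at least $\frac14$ in modulus. So that gap contributes no more than a constant times the unit intervals at its ends. Hence the integral is $\lesssim\int_{A_0}e^{-7|t-t'|/4}d\nu_1$.
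\end{itemize}
Choose $K_0$ in terms of $\eta$, then $D_0$, then $L$. In all three cases \eqref{eq:light} holds, and Proposition \ref{prop:A} realizes $\nu_1$. Gluing the two signed circuits along $u$ completes the proof.
\end{proof}

\chapter{Conclusions}

With transformers, a passive impedance of degree $n$ needs $\Theta(n)$ elements. Theorem \ref{thm:main} shows that forbidding them costs only a constant factor. By the analogy of \cite{Smith}, the same bound holds for mechanical networks of springs, dampers and inerters without levers.

The saving comes from working with open pieces which have more than two terminals. Bott and Duffin copy the whole remaining problem at each round. Here each block holds only its own modes, and a single node at each cut carries everything that the other blocks need to know about it.

We have determined the order of growth, but not the best constant. Ours is far too large for practical design, and the circuits we construct are generally not planar. Finding the exact worst-case number of elements in each degree remains open.

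\begin{thebibliography}{99}

\bibitem{BaezFong} J.\ C.\ Baez and B.\ Fong, A compositional framework for passive linear networks, \textsl{Theory Appl.\ Categ.}, 33, 2018. Available as arXiv:1504.05625.

\bibitem{BottDuffin} R.\ Bott and R.\ J.\ Duffin, Impedance synthesis without use of transformers, \textsl{J.\ Appl.\ Phys.}, 20, 1949, 816.

\bibitem{Brune} O.\ Brune, Synthesis of a finite two-terminal network whose driving-point impedance is a prescribed function of frequency, \textsl{J.\ Math.\ and Phys.}, 10, 1931, 191--236.

\bibitem{Clark} D.\ N.\ Clark, One dimensional perturbations of restricted shifts, \textsl{J.\ Analyse Math.}, 25, 1972, 169--191.

\bibitem{Darlington} S.\ Darlington, Synthesis of reactance 4-poles which produce prescribed insertion loss characteristics, \textsl{J.\ Math.\ and Phys.}, 18, 1939, 257--353.

\bibitem{FialkowGerst} A.\ Fialkow and I.\ Gerst, Impedance synthesis without mutual coupling, \textsl{Quart.\ Appl.\ Math.}, 12, 1955, 420--422.

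\bibitem{Gremban} K.\ D.\ Gremban, \textsl{Combinatorial Preconditioners for Sparse, Symmetric, Diagonally Dominant Linear Systems}, Ph.D.\ thesis, Carnegie Mellon University, 1996.

\bibitem{Guillemin} E.\ A.\ Guillemin, \textsl{Synthesis of Passive Networks}, Wiley: New York, 1957.

\bibitem{Hughes} T.\ H.\ Hughes, Why RLC realizations of certain impedances need many more energy storage elements than expected, \textsl{IEEE Trans.\ Automat.\ Control}, 62, 2017, 4333--4346. Available as arXiv:1611.06258.

\bibitem{HughesBicubic} T.\ H.\ Hughes, Minimal series-parallel network realizations of bicubic impedances. Available as arXiv:1804.01493.

\bibitem{HughesSmith} T.\ H.\ Hughes and M.\ C.\ Smith, On the minimality and uniqueness of the Bott--Duffin realization procedure, \textsl{IEEE Trans.\ Automat.\ Control}, 59, 2014, 1858--1873.

\bibitem{Kalman} R.\ Kalman, Old and new directions of research in system theory, in \textsl{Perspectives in Mathematical System Theory, Control, and Signal Processing}, Springer: Berlin, 2010, 3--13.

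\bibitem{Miyata} F.\ Miyata, A new system of two-terminal synthesis, \textsl{IRE Trans.\ Circuit Theory}, 2, 1955, 297--302.

\bibitem{Pantell} R.\ H.\ Pantell, A new method of driving-point impedance synthesis, \textsl{Proc.\ IRE}, 42, 1954, 861.

\bibitem{Pollard} B.\ S.\ Pollard, \textsl{Open Markov Processes and Reaction Networks}, Ph.D.\ thesis, University of California, Riverside, 2017.

\bibitem{Reza} F.\ M.\ Reza, Synthesis without ideal transformers, \textsl{J.\ Appl.\ Phys.}, 25, 1954, 807--808.

\bibitem{Rutishauser} H.\ Rutishauser, Der Quotienten-Differenzen-Algorithmus, \textsl{Z.\ Angew.\ Math.\ Phys.}, 5, 1954, 233--251.

\bibitem{Smith} M.\ C.\ Smith, Synthesis of mechanical networks: the inerter, \textsl{IEEE Trans.\ Automat.\ Control}, 47, 2002, 1648--1662.

\end{thebibliography}

\end{document}
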